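\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Ent}{\mathsf H}
\newcommand{\bfm}{\mathbf m}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Sharp trilinear estimates]{Sharp decay for non-degenerate trilinear oscillatory integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that trilinear oscillatory integral forms of convolution type on $\R^2$ with a smooth non-degenerate phase decay like $\lambda^{-1/3+\epsilon}$ on $L^3\times L^3\times L^3$. The exponent $1/3$ is optimal. This closes the gap left by the $\lambda^{-1/4}$ estimate of Gressman and Xiao and determines the decay exponent for every triple of Lebesgue spaces. The same argument gives the sharp exponent $1/3$ in the trilinear smoothing inequality for curved planar webs, and the sharp exponent $5/6$ for non-degenerate trilinear oscillatory forms on $\R^3$.
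\end{abstract}

\maketitle

\section{Introduction}

The theory of multilinear oscillatory integrals initiated by Christ, Li, Tao and Thiele \cite{CLTT} provides power decay in many singular situations, but it rarely identifies the power. The basic test case is the form of convolution type
\begin{equation}\label{form}
\Lambda(f,g,h)=\iint e^{i\lambda S(x,y)}f(x)g(y)h(x+y)\phi(x,y)\,dx\,dy,
\end{equation}
where $S$ is smooth and real, $\phi\in C_c^\infty$ and $\lambda\ge1$. Phases $S_1(x)+S_2(y)+S_3(x+y)$ can be absorbed into the three functions, and $S$ is called non-degenerate if
\[
DS:=\partial_x\partial_y(\partial_x-\partial_y)S\ne0\quad\text{on }\supp\phi .
\]
For such phases a $TT^*$ argument of Li \cite{Li} gives the sharp rate $\lambda^{-1/6}$ on $L^2\times L^2\times L^2$; see \cite{X,DSY}, where degenerate phases are also treated. Gressman and Xiao \cite{GX} obtained $\lambda^{-1/4}$ with larger Lebesgue exponents. They pointed out that the best conceivable rate is $\lambda^{-1/3}$, on $L^3\times L^3\times L^3$, and asked for the full range of valid estimates. Christ \cite[Section 2]{C} later recorded that the optimal rate for bounded functions was unknown even for $S=x^2y-xy^2$. Our main result determines it.

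\begin{theorem}\label{main}
If $DS\ne0$ on $\supp\phi$, then for every $\epsilon>0$
\[
|\Lambda(f,g,h)|\lesssim\lambda^{-\frac13+\epsilon}\|f\|_3\|g\|_3\|h\|_3 .
\]
\end{theorem}

\begin{corollary}\label{polytope}
Suppose also that $\phi\not\equiv0$, and let $p,q,r\in[1,\infty]$ satisfy $\frac1p+\frac1q+\frac1r\le2$. The norm of $\Lambda$ on $L^p\times L^q\times L^r$ is $\lambda^{-\gamma+o(1)}$, where
\[
\gamma=\min\Big\{\frac13,\ \frac13\Big(2-\frac1p-\frac1q-\frac1r\Big),\ \frac1{2p'},\ \frac1{2q'},\ \frac1{2r'}\Big\}.
\]
\end{corollary}

By the usual passage to sublevel sets, the part of $\supp\phi$ where $|S-S_1(x)-S_2(y)-S_3(x+y)|<\delta$ has measure $O(\delta^{1/3-\epsilon})$, uniformly in the measurable functions $S_i$.

The heart of the proof does not use the convolution structure, and it settles the non-degenerate cases of two related problems. The first is the trilinear smoothing inequality, which goes back to Bourgain \cite{B} and was proved for curved webs, with a small exponent, by Christ \cite{C}.

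\begin{theorem}\label{web}
Let $\varphi$ be smooth and real, and suppose that $\varphi_x$, $\varphi_y$ and $\partial_x\partial_y\log|\varphi_x/\varphi_y|$ do not vanish on $\supp\phi$. If $\widehat h$ is supported in $\{\lambda\le|\xi|\le2\lambda\}$, then
\[
\Big|\iint f(x)g(y)h(\varphi(x,y))\phi(x,y)\,dx\,dy\Big|\lesssim\lambda^{-\frac13+\epsilon}\|f\|_3\|g\|_3\|h\|_3 .
\]
\end{theorem}

The second concerns forms on $\R^3$. Here the estimates of Phong, Stein and Sturm \cite{PSS} stop at the exponent $1/2$. Christ \cite[Theorem 4.1]{C} obtained some exponent greater than $1/2$ for generic analytic phases, and asked for the optimal one \cite[Question 1.1]{C}. Write $S_{ij}=\partial_i\partial_jS$.

\begin{theorem}\label{space}
Let $S$ be smooth and real on $\R^3$ and let $\phi\in C_c^\infty(\R^3)$. Suppose that on $\supp\phi$ one has $S_{12}S_{13}S_{23}\ne0$ and $\vartheta\wedge d\vartheta\ne0$, where
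$\vartheta=dx_1/S_{23}+dx_2/S_{13}+dx_3/S_{12}$. Then
\[
\Big|\int_{\R^3}e^{i\lambda S(x)}\prod_{i=1}^3f_i(x_i)\,\phi(x)\,dx\Big|\lesssim\lambda^{-\frac56+\epsilon}\prod_{i=1}^3\|f_i\|_3 .
\]
\end{theorem}

At a given point this hypothesis is an open and dense condition on the $3$-jet of $S$. In all three theorems, for every admissible phase or web and every $\phi\not\equiv0$, the exponent cannot be increased even if $L^3$ is replaced by $L^\infty$. We do not know whether the factor $\lambda^\epsilon$ can be removed.

The proof has three parts. Section \ref{S2} reduces the theorems to a single inequality for wave packet transforms on a contact manifold. Section \ref{S3} attaches a Lipschitz function, its entropy profile, to a hypothetical counterexample. The Furstenberg set theorem of Ren and Wang \cite{RW}, which builds on work of Orponen and Shmerkin \cite{OS}, gives a differential inequality for the profile, and the uncertainty principle gives boundary conditions. Section \ref{S4} shows that these constraints rule out the counterexample. The theorem of Ren and Wang is the only deep result that we quote.

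The use of phase space boxes of all eccentricities, and the reduction of an incidence problem to a problem about Lipschitz functions of their sizes, follow Cohen, Pohoata and Zakharov \cite{CPZ}. Lemma \ref{up} is modelled on the two-ends Furstenberg inequality that Wang and Wu \cite{WW} introduced into restriction theory. Lemma \ref{compare} plays the role of the high-low inequality of Guth, Solomon and Wang \cite{GSW}.

\subsection*{Notation}
Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $\epsilon$ and on the fixed smooth data, but not on $\lambda$ or on the functions being estimated. We put $N=\lambda^{1/3}$ and assume that $N$ is large.

\section{Non-degeneracy and its phase space analogue}\label{S2}

On intervals of length $1/N$ only the quadratic part of a phase matters. Fix a bounded set $\mathcal B\subset C_c^\infty(\R)$, that is, a family with a common compact support and uniform bounds on each derivative, and put
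\[
Wf(x,\xi,\omega)=\sup_{\chi\in\mathcal B}N\Big|\int f(x+t)\chi(Nt)e^{-i\lambda(\xi t+\omega t^2/2)}\,dt\Big| .
\]

\begin{definition}
Let $M$ be a $3$-manifold with a $1$-form $\vartheta$ such that $\vartheta\wedge d\vartheta\ne0$ everywhere. A \emph{jet map} is a smooth map $j=(x,\xi,\omega):M\to\R^3$ for which $d\xi-\omega\,dx$ is a nowhere vanishing multiple of $\vartheta$. Jet maps $j_1,j_2$ are \emph{transverse} if $dx_1\wedge dx_2\wedge\vartheta\ne0$ everywhere.
\end{definition}

Every jet map is a local diffeomorphism. We give $M$ the measure $|\vartheta\wedge d\vartheta|$ and fix a compact set $M_0\subset M$.

\begin{theorem}\label{three}
If $j_1,j_2,j_3$ are pairwise transverse jet maps, then
\[
\int_{M_0}\prod_{i=1}^3Wf_i\circ j_i\lesssim N^{-3+\epsilon}\prod_{i=1}^3\|f_i\|_3 .
\]
\end{theorem}

This follows from a statement about two functions, whose proof occupies Sections \ref{S3} and \ref{S4}.

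\begin{theorem}\label{two}
Let $j_1,j_2$ be transverse jet maps and fix $C_0$. Let $f_1,f_2$ be nonzero functions in $L^2$ with $|f_i|\le1$, let $\alpha_i\ge N^{-C_0}$, and put $\beta_i=\alpha_i\|f_i\|_2^{-2/3}$. Then the set $E=\{m\in M_0:Wf_i(j_i(m))\ge\alpha_i,\ i=1,2\}$ satisfies
\[
|E|\,\beta_1\beta_2\min\{\beta_1,\beta_2\}\lesssim N^{-3+\epsilon}.
\]
\end{theorem}

\begin{proof}[Deduction of Theorem \ref{three}]
Normalize $\|f_i\|_3=1$, so that $Wf_i\lesssim N^{1/3}$. The part of $f_i$ where $|f_i|\notin[N^{-10},N^{10}]$ has transform $O(N^{-10})$ and may be discarded. Splitting the rest according to the dyadic size of $|f_i|$ gives $O(\log N)$ pieces $2^kf_i'$ with $|f_i'|\le1$ and $2^k\|f_i'\|_2^{2/3}\lesssim1$. For each triple of pieces, split $M_0$ according to the dyadic sizes $\alpha_i\lesssim1$ of $Wf_i'\circ j_i$. Sizes below $N^{-100}$ are negligible. Each remaining set $E$ contributes $O(|E|\beta_1\beta_2\beta_3)$. Apply Theorem \ref{two} to the two indices with the largest $\beta_i$.
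\end{proof}

We shall use the following remark. If $a$ ranges over a bounded subset of $C_c^\infty(\R^d)$, then for a suitable $\mathcal B$
\begin{equation}\label{tensor}
N^d\Big|\int a(Nt)\prod_{i=1}^df_i(x_i+t_i)e^{-i\lambda(\xi_it_i+\omega_it_i^2/2)}\,dt\Big|\lesssim\prod_{i=1}^dWf_i(x_i,\xi_i,\omega_i).
\end{equation}
Indeed, $a(t)=\sum_{k\in\Z^d}a_k\prod_i\chi(t_i)e^{ick_it_i}$ with fixed $c$ and $\chi$, where $|a_k|\le b_k$ for a fixed rapidly decreasing sequence $b_k$. Let $\mathcal B$ consist of the functions $b_k^{1/(d+1)}\chi(t)e^{ick_it}$.

\begin{proof}[Deduction of Theorems \ref{main} and \ref{web}]
Let $\Lambda_\varphi$ be the form \eqref{form} with $h(\varphi(x,y))$ in place of $h(x+y)$, where $\varphi_x\varphi_y\ne0$. In coordinates $(x,y,\zeta)$ put $\Psi=S+\zeta\varphi$, $\omega_3=-\Psi_{xy}/(\varphi_x\varphi_y)$, $\vartheta=d\zeta-\omega_3\,d\varphi$ and
\begin{gather*}
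j_1=(x,-\Psi_x,-\Psi_{xx}-\omega_3\varphi_x^2),\qquad j_2=(y,-\Psi_y,-\Psi_{yy}-\omega_3\varphi_y^2),\\
j_3=(\varphi,\zeta,\omega_3).
\end{gather*}
The three forms $d\xi_i-\omega_i\,dx_i$ are $-\varphi_x\vartheta$, $-\varphi_y\vartheta$ and $\vartheta$. The coefficient of $dx\wedge dy\wedge d\zeta$ in $\vartheta\wedge d\vartheta$ is $DS$ when $\varphi=x+y$, and it is $\zeta\,\partial_x\partial_y\log|\varphi_x/\varphi_y|$ when $S=0$. So in both theorems the $j_i$ are pairwise transverse jet maps, provided $\zeta\neq0$ in the second. With $z=(x,y)$, $t=(t_1,t_2)$ and $t_3=\varphi(z+t)-\varphi(z)$, Taylor's formula gives
\begin{equation}\label{taylor}
S(z+t)-S(z)+\sum_{i=1}^3(\xi_it_i+\omega_it_i^2/2)=O(|t|^3).
\end{equation}

Suppose that $\supp\widehat h\subset\lambda I$, with $I=[-1,1]$ for Theorem \ref{main} and $I=\pm[1,2]$ for Theorem \ref{web}. Using a bump $\chi_0$ of integral one, write $\Lambda_\varphi=N^2\int\Lambda_z\,dz$, where $\Lambda_z$ has the extra cutoff $\chi_0(Nt)$ at the point $z+t$. For fixed $z$ we have $\omega_3=b_0+b\zeta$. Let $\chi(Nt_3)=1$ on the support of the cutoff. Fourier inversion in the variable $s+bs^2/2$ gives
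\begin{align*}
h(\varphi(z)+t_3)&=\frac\lambda{2\pi}\int F_z(\zeta)e^{i\lambda(\zeta t_3+\omega_3t_3^2/2)}\,d\zeta,\\
F_z(\zeta)&=\int h(\varphi(z)+s)\chi(Ns)(1+bs)e^{-i\lambda(\zeta s+\omega_3s^2/2)}\,ds .
\end{align*}
If $\operatorname{dist}(\zeta,I)\ge1/2$, then $|F_z(\zeta)|\lesssim(N(1+|\zeta|))^{-100}\|h\|_3$ by non-stationary phase. For the other $\zeta$, use $|F_z(\zeta)|\le N^{-1}Wh(j_3)$ and estimate the integral in $t$ by \eqref{taylor} and \eqref{tensor}. Up to a negligible error, Theorem \ref{three} gives
\[
|\Lambda_\varphi|\lesssim N^2\int_{M_0}Wf(j_1)\,Wg(j_2)\,Wh(j_3)\lesssim N^{-1+\epsilon}\|f\|_3\|g\|_3\|h\|_3 .
\]
Separating positive and negative frequencies of $h$ proves Theorem \ref{web}.

For Theorem \ref{main}, use the translates of a smooth bump to write $f=\sum_nf_n$ with $\supp\widehat{f_n}\subset\lambda[n-1,n+1]$, and likewise for $g$ and $h$. Interpolation between $L^2$ and $L^\infty$ gives $\sum\|f_n\|_3^3\lesssim\|f\|_3^3$. We have
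\[
|\Lambda(f_a,g_b,h_n)|\lesssim N^{-1+\epsilon}(1+|a+n|+|b+n|)^{-3}\|f_a\|_3\|g_b\|_3\|h_n\|_3 .
\]
For bounded $|a+n|+|b+n|$ this is the case just treated, since $\Lambda$ is unchanged when $f,g$ are multiplied by $e^{i\lambda n\,\cdot}$ and $h$ by $e^{-i\lambda n\,\cdot}$. Otherwise it follows by non-stationary phase, since the spectrum of $f_a(x)g_b(y)h_n(x+y)$ is within $O(\lambda)$ of $\lambda(a+n,b+n)$. Summing by H\"older's inequality completes the proof.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{space}]
Write $\vartheta=\sum a_i\,dx_i$ and $\varrho=S_{12}S_{13}S_{23}$, so that $S_{ik}=\varrho a_ia_k$ for $i\ne k$. The maps $j_i=(x_i,-\partial_iS,\varrho a_i^2-S_{ii})$ satisfy $d\xi_i-\omega_i\,dx_i=-\varrho a_i\vartheta$, and hence are pairwise transverse jet maps. With $Q(x,t)=\frac12\varrho(x)(a(x)\cdot t)^2$ we have
\begin{equation}\label{taylor3}
S(x+t)-S(x)+\sum_i(\xi_it_i+\omega_it_i^2/2)=Q(x,t)+O(|t|^3).
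\end{equation}
Take a bump $\chi_0\ge0$ with $\chi_0(0)>0$ and put
\[
\Theta(x)=N^{7/2}\int\chi_0(Nt)e^{-i\lambda Q(x-t,t)}\,dt=N^{1/2}\int\chi_0(t)e^{-iNQ(x-t/N,t)}\,dt .
\]
The difference $NQ(x-t/N,t)-NQ(x,t)$ is bounded in $C^\infty$, and it is $O(1/N)$ where $a(x)\cdot t=0$. Stationary phase in the single variable $a(x)\cdot t$ shows that, near $\supp\phi$, $\Theta$ is bounded in $C^\infty$ and $|\Theta|\gtrsim1$. The form in the theorem equals
\[
N^{7/2}\iint e^{i\lambda(S(x+t)-Q(x,t))}\chi_0(Nt)\,\frac\phi\Theta(x+t)\prod_if_i(x_i+t_i)\,dt\,dx .
\]
By \eqref{taylor3} and \eqref{tensor} this is $\lesssim N^{1/2}\int_{M_0}\prod Wf_i\circ j_i\lesssim N^{-5/2+\epsilon}\prod\|f_i\|_3$.
\end{proof}

\section{Wave packets and entropy}\label{S3}

Suppose that Theorem \ref{two} fails, for some fixed $\epsilon$, along a sequence $N\to\infty$. We pass to subsequences freely. We may assume that $M_0$ is a small neighborhood of a point and that $f_1,f_2$ are supported in a fixed interval.

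Let $L=L(N)$ be an integer tending to infinity, and put $R=N^{1/L^2}$ and $K=N^{1/(2L)}$. We let $L$ grow so slowly that all losses of the form $(\log N)^{C(L)}$ below are at most $R$, and that rapidly decreasing tails cut off at distance $R$ are smaller than any fixed power of $1/N$.

\subsection{Boxes}
Write $j_1=(x,\xi,\omega)$, and let $y,\eta$ be the first two components of $j_2$. By transversality, $(x,y,\xi)$ and $(x,y,\eta)$ are coordinate systems. Thus $\xi=\Xi(x,y,\eta)$ with $\Xi_\eta\ne0$, and $\omega=\Omega(x,y,\xi)$ with $\Omega_y\ne0$. Since $\vartheta$ vanishes on the curves where $(y,\eta)$ is constant, $\omega=\Xi_x$. For points $m,m'$, with coordinates decorated accordingly, put
\[
\Delta(m,m')=\xi'-\Xi(x',y,\eta).
\]
Given three points $m_0,m,m'$, let $b=\Omega_y(m_0)$ and $\rho=|x-x_0|+|x'-x_0|+|y-y_0|$. Then
\begin{multline}\label{group}
\Delta(m_0,m')=\Delta(m_0,m)+\Delta(m,m')\\
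+(x'-x)\big\{b(y-y_0)+O\big(|\Delta(m_0,m)|+\rho|y-y_0|\big)\big\}.
\end{multline}
To see this, let $A(t)=\Xi(t,y,\eta)-\Xi(t,y_0,\eta_0)$. Then $A(x)=\Delta(m_0,m)$ and $A(x')=\Delta(m_0,m')-\Delta(m,m')$. Between $x$ and $x'$ we have $A'=(b+O(\rho))(y-y_0)+O(|A|)$, and Gronwall's inequality gives \eqref{group}.

A \emph{type} is an element $\tau=(u,v,w)$ of
$\mathcal D=\{0\le u,v\le2,\ 0\le w\le u+v\}$. Define the boxes
\[
CB(m,\tau)=\{m':|x'-x|\le CN^{-u},\ |y'-y|\le CN^{-v},\ |\Delta(m,m')|\le CN^{-w}\}.
\]
Since $w\le u+v$, \eqref{group} shows that the relation $m'\in CB(m,\tau)$ is symmetric and transitive up to replacing $C$ by $O(C+C^2)$. In the same sense, exchanging $j_1$ and $j_2$ only exchanges $u$ and $v$, because $\Xi_\eta\ne0$. If $v\le\min\{u,w\}$, the relation is also equivalent to
\begin{equation}\label{jets}
|x'-x|\le CN^{-u},\quad|\omega'-\omega|\le CN^{-v},\quad|\xi'-\xi-\omega\cdot(x'-x)|\le CN^{-w},
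\end{equation}
because $\Delta(m,m')=\xi'-\xi-\omega\cdot(x'-x)+O(|x'-x|^2)$ and $\Omega_y\neq0$.

A box of type $\tau$ has volume comparable to $N^{-u-v-w}$. A maximal disjoint family of boxes $cB(m,\tau)$, with $c$ small, therefore yields a partition $\Q_\tau$ of a fixed neighborhood of $M_0$ with two properties. The cell $\Q_\tau(m)$ containing $m$ lies in $B(m,\tau)$. If $\tau\le\tau'$ coordinatewise and $C\ge2$, then $CB(m,\tau)$ meets at most $C^{O(1)}N^{|\tau'-\tau|_1}$ cells of $\Q_{\tau'}$.

\subsection{A chain of wave packet decompositions}
For $0\le l\le L$ put
\[
v_l=l/L,\qquad u_l=(3-v_l)/2,\qquad w_l=u_l+v_l=3-u_l,\qquad r_l=N^{-u_l},
\]
so that $r_{l+1}=Kr_l$. A \emph{packet} of level $l$ is a triple $T=(x_T,\xi_T,\omega_T)$ in $N^{-u_l}\Z\times N^{-w_l}\Z\times N^{-v_l}\Z$. Fix a smooth real $\psi$ supported in $[-1,1]$ with $\sum_n\psi(t-n)^2=1$, and let
\[
\psi_T(x_T+t)=(2\pi r_l)^{-1/2}\psi(t/r_l)e^{i\lambda(\xi_Tt+\omega_Tt^2/2)} .
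\]
The $\psi_T$ with a given level and a given \emph{slope} $\omega_T$ form a Parseval frame of $L^2(\R)$. Give each slope of level $l+1$ a nearest slope of level $l$ as its parent. For $m\in M_0$ let $\omega_L(m)$ be a slope of level $L$ nearest to $\omega(m)$, and let $\omega_l(m)$ be its ancestors. Only these slopes will be used, and $O(1)$ of them have level $0$.

We prune $f_1$ one level at a time. For a packet $T$ of level $0$ let $c_T=\langle f_1,\psi_T\rangle$. Once the coefficients of level $l$ are defined, we select a dyadic number $a_l$ and put
\[
\T_l=\{T\text{ of level }l:a_l\le|c_T|<2a_l\},\qquad f_{l,\omega}=\sum_{T\in\T_l,\ \omega_T=\omega}c_T\psi_T .
\]
For $T'$ of level $l+1$ we then let $c_{T'}=\langle f_{l,\omega},\psi_{T'}\rangle$, where $\omega$ is the parent of $\omega_{T'}$. Each $f_{l,\omega}$ has $L^2$ norm $O(1)$.

For a fixed slope, $\sum_TW\psi_T\lesssim N^3$ on $j_1(M_0)$, so coefficients below $N^{-C_0-10}$ are negligible. As $W$ is subadditive, pigeonholing at each level lets us choose $N^{-C_0-10}\le a_l\lesssim1$ and $E'\subset E$ with $|E'|\ge|E|/R$ so that
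\[
Wf_{L,\omega_L(m)}(j_1(m))\ge\alpha_1/R\qquad(m\in E').
\]
We do the same for $f_2$ and $j_2$, with a common set $E'$.

For $T$ of level $L$ and slope $\omega_L(m)$, the quantity $W\psi_T(j_1(m))$ vanishes unless $|x_T-x|\lesssim1/N$. It is at most $N^{1/2}$ times a rapidly decreasing function of $N^2|\xi_T-\xi-\omega\cdot(x_T-x)|$. Hence
\begin{equation}\label{last}
\alpha_1\lesssim RN^{1/2}a_L,
\end{equation}
and for each $m\in E'$ we can choose $T_L(m)\in\T_L$ of slope $\omega_L(m)$ with $|x_T-x|\lesssim1/N$ and $|\xi_T-\xi-\omega\cdot(x_T-x)|\le RN^{-2}$.

Sort the packets $T'$ of level $l+1$ into \emph{groups} $\Gamma$ according to the value of $(x_{T'},\omega_{T'},\lfloor N^{w_l}\xi_{T'}\rfloor)$. Let $\mathcal N(\Gamma)$ consist of those $T\in\T_l$ for which, for some $T'\in\Gamma$, $\omega_T$ is the parent of $\omega_{T'}$ and
\begin{equation}\label{near}
|x_T-x_{T'}|\le2r_{l+1},\qquad N^{w_l}|\xi_T-\xi_{T'}-\omega_{T'}(x_T-x_{T'})|\le R .
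\end{equation}

\begin{lemma}\label{step}
If $\Gamma$ meets $\T_{l+1}$, then
\[
a_{l+1}^2\,\#(\Gamma\cap\T_{l+1})\lesssim a_l^2\,\#\mathcal N(\Gamma),\qquad a_{l+1}\lesssim K^{-1/2}a_l\,\#\mathcal N(\Gamma).
\]
\end{lemma}

\begin{proof}
If $\omega_T$ is the parent of $\omega_{T'}$, then $\lambda|\omega_T-\omega_{T'}|r_l^2\le1$. Thus $|\langle\psi_T,\psi_{T'}\rangle|$ is at most $K^{-1/2}$ times a rapidly decreasing function of the second expression in \eqref{near}, and it vanishes if the first condition there fails. So for $T'\in\Gamma$ the number $c_{T'}$ differs from $\langle\sum_{T\in\mathcal N(\Gamma)}c_T\psi_T,\psi_{T'}\rangle$ by at most $a_{l+1}/2$. The first bound follows from the frame property at both levels, and the second from the triangle inequality.
\end{proof}

\subsection{The entropy profile}
Choose $m\in E'$ uniformly at random and put $T_L=T_L(m)$. Given $T_{l+1}$, let $\Gamma_l$ be its group and choose $T_l$ uniformly from the nonempty set $\mathcal N(\Gamma_l)$. Run the same procedure for $f_2$, ending with a packet $\widetilde T_0$. Let $\bfm$ be the point with
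\[
x(\bfm)=x_{T_0},\qquad y(\bfm)=x_{\widetilde T_0},\qquad\Delta(m,\bfm)=0 .
\]
Summing the geometric series in \eqref{near} gives $\bfm\in O(1)B(m,(1,1,2))$ and $|x_{T_l}-x(\bfm)|\lesssim r_l$. It also gives $|\omega_{T_l}-\omega(m)|\lesssim N^{-v_l}$ and
\[
|\xi_{T_l}-\xi(m)-\omega(m)(x_{T_l}-x(m))|\lesssim RN^{-w_l}.
\]
Consequently $T_l$ and $j_1(\bfm)$ satisfy \eqref{jets} for the type $(u_l,v_l,w_l)$, with $C=O(R)$.

Say that a discrete random variable \emph{has type} $\tau$ if it and $\Q_\tau(\bfm)$ determine each other up to $R^{O(1)}$ possibilities. We have just seen that
\begin{equation}\label{types}
\begin{gathered}
T_l\text{ has type }(u_l,v_l,w_l),\qquad\Gamma_l\text{ has type }(u_{l+1},v_{l+1},w_l),\\
(T_l,\Gamma_l)\text{ has type }(u_l,v_{l+1},w_l).
\end{gathered}
\end{equation}

Next we make the law of $\bfm$ uniform. There are $n=O(L^3)$ types in $L^{-1}\Z^3$, each with $O(N^8)$ cells. Pigeonholing gives a set $G_0$ of probability $p_0\ge(\log N)^{-C(L)}$ on which, for each of these types, the probability of the cell is constant within a factor $2$. Repeatedly delete any cell in which the surviving part of $G_0$ has less than the fraction $p_0/(2n)$ of the probability of the cell. The set $G$ that remains has probability at least $p_0/2$.

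From now on we condition on the event $\bfm\in G$, and $\nu$ denotes the conditional law of $\bfm$. For each of the $n$ types, all cells meeting $G$ have the same $\nu$-measure within a factor $R$. Let $\Ent$ denote Shannon entropy to base $N$. The conditioned process has relative entropy at most $\log_NR=L^{-2}$ with respect to the original one, in which $T_l$ is uniform on $\mathcal N(\Gamma_l)$ given $\Gamma_l$. The chain rule for relative entropy therefore gives
\begin{equation}\label{KL}
\mathbb E\log_N\#\mathcal N(\Gamma_l)\le\Ent(T_l\mid\Gamma_l)+L^{-2}.
\end{equation}

Put $\hh_N(\tau)=\Ent(\Q_\tau(\bfm))$. Up to errors $O(1/\log N)$, this function is nondecreasing and $1$-Lipschitz in each variable. Up to the same errors it is \emph{submodular}: an increment in one variable does not decrease when the other two variables are lowered, provided all four types lie in $\mathcal D$. This holds because conditioning reduces entropy and $B(m,\tau)\cap B(m,\tau')=B(m,\max\{\tau,\tau'\})$.

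Along a subsequence, $\hh_N$ converges uniformly to a function $\hh$ that has these properties exactly. Rounding types up to $L^{-1}\Z^3$ shows that, for fixed $C\ge1$,
\begin{equation}\label{uniform}
\nu(CB(m,\tau))=N^{-\hh(\tau)+o(1)}\qquad\text{uniformly in }m\in G,\ \tau\in\mathcal D .
\end{equation}
We write $H(u,v)=\hh(u,v,u+v)$.

\subsection{The differential inequality}
Outside a null set of $u$, the derivative $\partial_u\hh(u,v',w')$ exists for all rational $v',w'$ with $0\le v'\le2$ and $0\le w'<u+v'$. For such $u$ and for $v>0$ define
\[
k_x(u,v)=\inf\{\partial_u\hh(u,v',w'):v',w'\in\mathbb Q,\ 0\le v'<v,\ 0\le w'<u+v'\}.
\]
Put $k_x=1$ in the remaining cases. Then $0\le k_x\le1$, and $k_x$ is nonincreasing and left continuous in $v$. If $u<u'$, $(u,v,w)\in\mathcal D$ and $v^+>v$, submodularity gives
\begin{equation}\label{sandwich}
\int_u^{u'}k_x(s,v^+)\,ds\le\hh(u',v,w)-\hh(u,v,w)\le\int_u^{u'}k_x(s,w-s)\,ds .
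\end{equation}
Define $k_y(u,v)$ from $\partial_v\hh$ in the same way. It is nonincreasing and left continuous in $u$.

Let $|P|_\delta$ denote the $\delta$-covering number. A nonempty bounded set $P$ is a $(\delta,s,C)$-set if $|P\cap B_r|_\delta\le Cr^s|P|_\delta$ for every ball of radius $r\in[\delta,1]$. Lines are identified with points by their slope and intercept. The following is \cite[Theorem 4.1]{RW} after point-line duality; see also \cite[Theorem 3.6]{OPP}.

\begin{theorem}[Ren--Wang]\label{RW}
Let $s\in(0,1]$, $q\in(0,2]$, $\varepsilon>0$ and $C\ge1$. There is $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal L\subset[-C,C]^2$ be a $(\delta,q,\delta^{-\eta})$-set of lines. Suppose that the $C\delta$-neighborhood of each $\ell\in\mathcal L$ contains a $(\delta,s,\delta^{-\eta})$-set $P_\ell\subset[-C,C]^2$. Then
\[
\Big|\bigcup_{\ell}P_\ell\Big|_\delta\ge\delta^{-s-\min\{q,(s+q)/2,1\}+\varepsilon}.
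\]
\end{theorem}

\begin{lemma}\label{local}
For almost every $(u,v)\in(0,2)^2$ there is $c=c(u,v)\in[0,1]$ such that $H_u=c+k_x$, $H_v=c+k_y$, and
\begin{equation}\label{ST}
c\ge\min\{1,k_x+k_y\}\quad\text{if }k_xk_y>0 .
\end{equation}
\end{lemma}

\begin{proof}
For almost every $(u,v)$, the function $H$ is differentiable at $(u,v)$, the function $k_x(u,\cdot)$ is continuous at $v$, and $u$ is a Lebesgue point of $k_x(\cdot,v')$ for all rational $v'$. Put $w=u+v$ and $\tau=(u,v,w)$. By \eqref{sandwich} and the monotonicity of $k_x$, for $\tau'=(u',v',w')\in\mathcal D$ we have
\[
\hh(\tau')=H(w'-v',v')+k_x(u,v)(u'+v'-w')+o(|\tau'-\tau|).
\]
So $\hh$ is differentiable at $\tau$ relative to $\mathcal D$, with first partial derivative $k_x$. By symmetry its gradient is $(k_x,k_y,c)$ at almost every such point, with $0\le c\le1$. This gives the formulas for $H_u$ and $H_v$.

Suppose that $k_xk_y>0$. Take $\eta$ from Theorem \ref{RW} with $s=k_x$ and $q=k_y+c$. Fix $t<\min\{u,v\}$ so small that $\hh$ differs from its linearization by at most $\eta t/10$ within distance $3t$ of $\tau$, and let $\delta=N^{-t}$. Fix $m_0\in G$. On $O(1)B(m_0,\tau)$ use the coordinates
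\[
X=N^u(x-x_0),\qquad Y=N^v(y-y_0),\qquad Z=N^w\Delta(m_0,m)/b .
\]
Let $p(m)=(X,Z)$, and let $\ell(m)$ be the line through $p(m)$ with slope $Y$. By \eqref{group},
\[
Z'-Z-Y(X'-X)=N^w\Delta(m,m')/b+O(\delta).
\]
Hence, for $0\le\theta\le t$ and up to constant dilations, we have the following dictionary.
\begin{itemize}
\item The lines $\ell(m),\ell(m')$ are within $N^{-\theta}$ exactly when $m,m'$ share a box of type $\tau+(0,\theta,\theta)$.
\item The points $p(m),p(m')$ are within $\delta$ exactly when $m,m'$ share a box of type $\tau+(t,0,t)$.
\item The map $p$ sends $B(m,\tau+(0,t,t))$ into the $O(\delta)$-neighborhood of $\ell(m)$. Two points of this box have images within $N^{-\theta}$ exactly when they share a box of type $\tau+(\theta,t,t)$.
\end{itemize}

By \eqref{uniform}, the corresponding covering numbers for $G$ are ratios of measures of boxes, up to factors $N^{o(1)}$. Thus, for large $N$, the set $\ell(G\cap B(m_0,\tau))$ is a $(\delta,k_y+c,\delta^{-\eta})$-set. For each $m\in G\cap B(m_0,\tau)$, the set $p(G\cap B(m,\tau+(0,t,t)))$ is a $(\delta,k_x,\delta^{-\eta})$-set. The union of these sets has $\delta$-covering number at most $\delta^{-k_x-c-\eta}$. Applying Theorem \ref{RW} and letting $\varepsilon,\eta\to0$, we get
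\[
c\ge\min\{k_y+c,\ (k_x+k_y+c)/2,\ 1\}.
\]
Since $k_y>0$, this is \eqref{ST}.
\end{proof}

\subsection{The boundary conditions}
Consider the quadrilateral
\[
\K=\{(u,v):u,v\ge0,\ 2u+v\le3,\ u+2v\le3\}.
\]
For $0\le t\le3/2$ put $t^*=\min\{(3-t)/2,\,3-2t\}$. The packets of $f_1$ correspond to the \emph{first wall} $\{(v^*,v):v\le1\}$ of $\K$, and those of $f_2$ to the \emph{second wall} $\{(u,u^*):u\le1\}$. The walls meet at $(1,1)$. Define
\[
\sigma_x(u)=k_x(u,u^*),\quad\sigma_y(v)=k_y(v^*,v),\quad\kappa_x(u)=\int_0^u\sigma_x,\quad\kappa_y(v)=\int_0^v\sigma_y .
\]
Then $k_x\ge\sigma_x$ and $k_y\ge\sigma_y$ in $\K$. Define Lipschitz functions $\Phi_1,\Phi_2$ vanishing at $0$ by
\begin{equation}\label{Phi}
\begin{aligned}
\Phi_1'(v)&=\min\Big\{\sigma_y(v),\ \frac d{dv}H(v^*,v)+\sigma_x(v^*)-\frac12\Big\}&&(0<v<1),\\
\Phi_2'(u)&=\min\Big\{\sigma_x(u),\ \frac d{du}H(u,u^*)+\sigma_y(u^*)-\frac12\Big\}&&(0<u<1),
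\end{aligned}
\end{equation}
and by $\Phi_1'=\sigma_y$, $\Phi_2'=\sigma_x$ on $(1,3/2)$.

\begin{lemma}\label{boundary}
There are real numbers $e_1,e_2$ such that $\|f_i\|_2^2\ge N^{e_i-o(1)}$ and
\begin{gather}
H(u,0)\ge u+e_1,\qquad H(0,v)\ge v+e_2\qquad(0\le u,v\le3/2),\label{frostman}\\
|E|\le N^{H(1,1)-4+o(1)},\qquad\alpha_i^2\le N^{1+e_i+\Phi_i(1)-H(1,1)+o(1)}.\label{sizes}
\end{gather}
\end{lemma}

\begin{proof}
Each cell of type $(1,1,2)$ has $\nu$-measure at most $N^{-4+o(1)}/|E|$, which gives the bound for $|E|$. For the rest it suffices to treat $i=1$.

Let $e_1=H(3/2,0)+\lim2\log_Na_0$. We have $\#\T_0\lesssim a_0^{-2}\|f_1\|_2^2$, and $\Ent(T_0)\to H(3/2,0)$, so $\|f_1\|_2^2\ge N^{e_1-o(1)}$. A cell of type $(u,0,u)$ confines $x_{T_0}$ to an interval of length $O(N^{-u})$. Since $|f_1|\le1$, it confines $T_0$ to $O(a_0^{-2}N^{-u})$ packets. This proves \eqref{frostman}.

Put $\Pi_l=\hh_N(u_l,v_l,w_l)+2\log_Na_l$, so that $\Pi_0\to e_1$. Note that $\Ent(T_{l+1}\mid\Gamma_l)\le\mathbb E\log_N\#(\Gamma_l\cap\T_{l+1})$. Taking logarithms and expectations in Lemma \ref{step}, and using \eqref{KL} and \eqref{types}, we obtain
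\begin{align*}
\Pi_{l+1}-\Pi_l&\le\hh_N(u_l,v_{l+1},w_l)-\hh_N(u_l,v_l,w_l)+O(L^{-2}),\\
2\log_N\frac{a_{l+1}}{a_l}&\le-\frac1{2L}+2\hh_N(u_l,v_{l+1},w_l)-2\hh_N(u_{l+1},v_{l+1},w_l)+O(L^{-2}).
\end{align*}

Fix a finite partition of $[0,1]$. Let $[v,v']$ be one of its intervals, and put $u=v^*$, $u'=(v')^*$, $w=u'+v$. If $[v_l,v_{l+1}]\subset[v,v']$, submodularity lets us replace $(u_l,w_l)$ by $(u',w)$ on the right of the first inequality, and $(v_{l+1},w_l)$ by $(v,w)$ on the right of the second. Both sums over $l$ then telescope. By \eqref{sandwich} and its analogue for $k_y$, the increase of $\Pi$ across $[v,v']$ is at most $o(1)$ plus the smaller of
\[
\int_v^{v'}k_y(w-s,s)\,ds,\qquad H(u',v')-H(u,v)-\frac{v'-v}2+2\int_{u'}^uk_x(s,w-s)\,ds .
\]
A step that straddles a point of the partition increases $\Pi$ by at most $O(1/L)$.

Now let the mesh tend to zero. In both integrals $w-s$ tends to $s^*$ from below. By left continuity and dominated convergence we may replace the integrands by $\sigma_y(s)$ and $\sigma_x(s)$, with total error tending to zero. The two expressions become the integrals over $[v,v']$ of the two entries defining $\Phi_1'$. By the Lebesgue differentiation theorem, the sum of their minima tends to $\Phi_1(1)$. Hence $\Pi_L\le e_1+\Phi_1(1)+o(1)$, and \eqref{last} completes the proof.
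\end{proof}

\section{Proof of the main theorem}\label{S4}

It remains to derive a contradiction from Lemmas \ref{local} and \ref{boundary}. On $\K$ define
\begin{align*}
P_1(u,v)&=H(u,v)-\Phi_1(v)-2\Phi_2(u)-\tfrac13(u+2v+e_1+2e_2),\\
P_2(u,v)&=H(u,v)-2\Phi_1(v)-\Phi_2(u)-\tfrac13(2u+v+2e_1+e_2).
\end{align*}
Lemma \ref{boundary} gives
\[
|E|\beta_1\beta_2^2\le N^{-3-P_1(1,1)/2+o(1)},\qquad|E|\beta_1^2\beta_2\le N^{-3-P_2(1,1)/2+o(1)} .
\]
So we need $P_i(1,1)\ge0$ for one of $i=1,2$. By \eqref{Phi},
\[
\frac d{dv}P_1(v^*,v)=\frac d{dv}H(v^*,v)-\Phi_1'(v)+\sigma_x(v^*)-\frac12\ge0\qquad(0<v<1),
\]
and similarly for $P_2$. It therefore suffices to prove that
\begin{equation}\label{goal}
P_i\ge0\text{ at some point of the $i$th wall, for $i=1$ or $i=2$.}
\end{equation}
We shall prove one lower bound for $H$ throughout $\K$ by passing to coarser scales, and another at a well-chosen point by passing to finer scales. Both use the following elementary fact.

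\begin{lemma}\label{gap}
Let $\Psi$ be Lipschitz on $[0,t_0]$ and let $F\subset[0,t_0]$ be measurable. Suppose that $\Psi'\le0$ almost everywhere on $F$, and that $\Psi(t')-\Psi(t)\le|F\cap[t,t']|$ whenever $t<t'$ and $t'\in F$. Then $\Psi\le\Psi(0)$ on $F$.
\end{lemma}

\begin{proof}
Given $t'\in F$, choose a compact $F_0\subset F\cap[0,t']$ that contains $t'$ and omits measure less than $\varepsilon$ from this set. The integral of $\Psi'$ over $F_0$ is at most $0$. Each component of $(0,t')\setminus F_0$ has its right endpoint in $F$, so together the components contribute at most $\varepsilon$.
\end{proof}

\subsection{Passing to coarser scales}
Let $\bar u$ and $\bar v$ be the largest zeros of $\kappa_x$ and $\kappa_y$ in $[0,3/2]$.

\begin{lemma}\label{up}
For every $(u,v)\in\K$,
\[
H(u,v)\ge v+e_2+\Phi_2(u)+\tfrac12(u-\bar u)_++\tfrac12\kappa_x(u).
\]
The inequality obtained by exchanging the two functions also holds.
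\end{lemma}

\begin{proof}
Put $J(u,v)=H(u,v)-v-\Phi_2(u)$ and $\mu(u)=\min_{0\le v\le u^*}J(u,v)$. The function $\mu$ is Lipschitz. For $u\le\bar u$ we have $\Phi_2(u)\le0$, so \eqref{frostman} and the monotonicity of $H$ give $\mu(u)\ge e_2$, as required.

Let $(u,v)\in\K$ and $0<s<u$. Move from $(u,v)$ in the direction $(-1,1)$, continuing along the second wall if it is reached, until the first coordinate equals $s$. The second coordinates at the end of the whole path and at the end of its first segment are
\[
v''=\min\{u+v-s,(3-s)/2\},\qquad v'=\min\{v'',3-u-v\},
\]
and $u-s=(v'-v)+2(v''-v')$. Parametrize the path by its first coordinate. On the first segment the derivative of $J$ is $k_x-k_y+1-\Phi_2'\ge1-k_y$. On the wall it is at least $1-\sigma_y$, by \eqref{Phi}. Since $k_y$ is nonincreasing in its first variable,
\begin{equation}\label{path}
J(u,v)\ge J(s,v'')+(u-s)-\int_v^{v'}k_y(s,r)\,dr-2\int_{v'}^{v''}k_y(s,r)\,dr .
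\end{equation}
The calculation is valid for almost every $(u,v)$ by Fubini's theorem, and \eqref{path} extends to all $(u,v)$ by continuity.

Let $F$ be the set of $s$ such that $\sigma_x(s)>0$ and Lemma \ref{local} holds at $(s,r)$ for almost every $r$. For $s\in F$ and almost every $r<s^*$, \eqref{ST} gives $c\ge k_y$ and hence $J_v(s,r)\ge2k_y(s,r)-1$. Using this to bound both integrals in \eqref{path}, we find
\[
J(u,v)\ge\tfrac12J(s,v)+\tfrac12J(s,v')+\tfrac12(u-s).
\]
Thus
\begin{equation}\label{jump}
\mu(u)-\mu(s)\ge\tfrac12(u-s)\qquad(s\in F,\ u>s).
\end{equation}

We claim also that
\begin{equation}\label{derivative}
\mu'\ge\tfrac12(1+\sigma_x)\quad\text{almost everywhere on }F .
\end{equation}
Let $u\in F$ be a Lebesgue point of $\sigma_x$ at which $\mu$ is differentiable, and choose $v$ with $J(u,v)=\mu(u)$. The limit
\[
\theta=\lim_{t\downarrow0}\ \operatorname*{ess\,sup}_{0<b<t}k_y(u-t,v+b)
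\]
exists by monotonicity. From \eqref{path} we get $\mu'(u)\ge1-\theta$, which suffices if $\theta\le\frac12(1-\sigma_x(u))$.

Otherwise choose $\theta'$ with $\frac12(1-\sigma_x(u))<\theta'<\theta$. For each small $t$ there is $b\in(0,t)$ such that $k_y(r,v+b)>\theta'$ for all $r\le u-t$, and such that Lemma \ref{local} holds at $(r,v+b)$ for almost every $r$. For $r\le u-2t$ these points lie in $\K$, so there
\[
J_u\ge c\ge\min\{1,\sigma_x(r)+\theta'\}\,\mathbf 1_{\sigma_x(r)>0}.
\]
Integrate over $[s,u-2t]$ and let $t\to0$ to obtain
\[
\mu(u)-\mu(s)\ge J(u,v)-J(s,v)\ge\int_s^u\min\{1,\sigma_x+\theta'\}\,\mathbf 1_{\sigma_x>0}.
\]
Hence $\mu'(u)\ge\min\{1,\sigma_x(u)+\theta'\}$, which proves \eqref{derivative}.

Finally fix $u>\bar u$. By \eqref{jump} and \eqref{derivative}, Lemma \ref{gap} applies to the function $\Psi(t)=\mu(u-t)+\frac12\int_{u-t}^u(1+\sigma_x)$ and the set $\{t\ge0:u-t\in F\}$. It gives $\mu(u)\ge\mu(s)+\frac12\int_s^u(1+\sigma_x)$ for all $s\in F$ with $s<u$. Let $s$ decrease to $\bar u$ in $F$.
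\end{proof}

\subsection{Choosing a point}
Put $V(u,v)=H(u,v)-3\kappa_x(u)-3\kappa_y(v)$. Let $(\tilde u,\tilde v)$ be the last point of $\K$ on the segment from the origin to $(\bar u,\bar v)$. By \eqref{frostman},
\[
V(\tilde u,\tilde v)=H(\tilde u,\tilde v)\ge\max\{\tilde u+e_1,\tilde v+e_2\}.
\]
Among the points of $\K$ with $u\ge\tilde u$, $v\ge\tilde v$ and $V(u,v)\ge V(\tilde u,\tilde v)$, fix one, $O=(u,v)$, for which $u+v$ is largest.

If $(\tilde u,\tilde v)\ne(\bar u,\bar v)$, then $(\tilde u,\tilde v)$ lies on a wall and equals $O$. In every case, therefore, $\tilde u+(u-\bar u)_+=u$. Add one third of the inequality $V(O)\ge\tilde u+e_1$ to two thirds of Lemma \ref{up}. The result is
\[
H(O)\ge\kappa_y(v)+\tfrac43\kappa_x(u)+\tfrac23\Phi_2(u)+\tfrac13(u+2v+e_1+2e_2).
\]
Since $\kappa_y\ge\Phi_1$ and $\kappa_x\ge\Phi_2$, this and its symmetric counterpart give
\begin{equation}\label{atO}
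P_1(O)\ge0,\qquad P_2(O)\ge0 .
\end{equation}
If $O$ lies on a wall, \eqref{goal} is proved. Assume from now on that it does not.

Let $\K_O=\{(a,b):a,b\ge0,\ O+(a,b)\in\K\}$, and define
\begin{gather*}
X(a)=\kappa_x(u+a)-\kappa_x(u),\qquad Y(b)=\kappa_y(v+b)-\kappa_y(v),\\
U(a,b)=H(u+a,v+b)-H(u,v)-X(a)-Y(b).
\end{gather*}
The maximality of $O$ implies
\begin{equation}\label{maximal}
U(a,b)<2X(a)+2Y(b)\qquad\text{on }\K_O\setminus\{0\}.
\end{equation}

\subsection{A comparison lemma}
The next lemma replaces $c$ by a function of $a+b$ alone.

\begin{lemma}\label{compare}
There is a measurable $\bar c$ with values in $[0,1]$ such that
\begin{equation}\label{minorant}
U(a,b)\ge\int_0^{a+b}\bar c\qquad\text{on }\K_O,
\end{equation}
and such that, for almost every $(a,b)\in\K_O$,
\begin{equation}\label{product}
\bar c(a+b)\ge\min\{1,X'(a)+Y'(b)\}\quad\text{if }X'(a)Y'(b)>0 .
\end{equation}
\end{lemma}

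\begin{proof}
Regard $c$, $d_x=k_x-\sigma_x$ and $d_y=k_y-\sigma_y$ as functions of $(a,b)\in\K_O$, and extend $d_x,d_y$ by zero to the rest of the quadrant. They are nonnegative, $d_x$ is nonincreasing in $b$, and $d_y$ is nonincreasing in $a$. By Lemma \ref{local}, $\nabla U=(c+d_x,c+d_y)$ almost everywhere.

Call $t$ good if this formula holds almost everywhere on the segment $a+b=t$ of $\K_O$. Almost every $t$ is good. For good $t$ the quantity
\[
I(t)=U(a,b)-\int_0^ad_x(r,t-r)\,dr-\int_0^bd_y(t-r,r)\,dr\qquad(a+b=t)
\]
has derivative zero along the segment, so it depends only on $t$.

Let $t<t'$ be good. For almost every $a$ such that $(a,b)=(a,t-a)$ and $(a,b')=(a,t'-a)$ lie in $\K_O$, the monotonicity of $d_x$ and $d_y$ gives
\[
I(t')-I(t)\ge\int_b^{b'}\big(c(a,r)+d_y(a,r)-d_y(t'-r,r)\big)\,dr\ge\int_b^{b'}c(a,r)\,dr .
\]
Such $a$ exist when $t,t'$ are near any given interior value of $a+b$. Hence $I$ is nondecreasing, and $I'(a+b)\ge c(a,b)$ almost everywhere. Also $I(0+)=0$.

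Put $\bar c=\min\{1,I'\}$. For good $t=a+b$ we have $U(a,b)\ge I(t)\ge\int_0^t\bar c$, and \eqref{minorant} follows by continuity. Since $k_x\ge X'$ and $k_y\ge Y'$, \eqref{product} follows from \eqref{ST}.
\end{proof}

\subsection{Passing to finer scales}
We first show that $\bar c=1$ almost everywhere near $0$. Choose $t_0>0$ so that $\K_O$ contains the triangle $a,b\ge0$, $a+b\le2t_0$. On $[0,t_0]$ define the Lipschitz function
\[
\mu(t)=\min\{X(a)+Y(b):a,b\ge0,\ a+b=t\}.
\]
Let $F$ be the set of $t\in(0,t_0)$ such that $\bar c(t)<1$ and \eqref{product} holds almost everywhere on the segment $a+b=t$. We check the hypotheses of Lemma \ref{gap} for $\Psi(t)=2\mu(t)-\int_0^t\bar c$.

Let $(a,b)$ attain $\mu(t)$. For $s>0$,
\begin{equation}\label{moves}
\mu(t+s)-\mu(t)\le\min\{X(a+s)-X(a),\,Y(b+s)-Y(b)\}.
\end{equation}
If $t+s\in F$, then $X'+Y'\le1$ almost everywhere on the segment at level $t+s$. The two increments in \eqref{moves} then have sum at most $s$, so
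\[
\Psi(t+s)-\Psi(t)\le\int_t^{t+s}(1-\bar c)\le|F\cap[t,t+s]| .
\]

Next let $\tilde c=\bar c$ where $\bar c<1$, and $\tilde c=2$ elsewhere. By \eqref{product}, $2\min\{X'(a'),Y'(b')\}\le\tilde c(a'+b')$ for almost every $(a',b')$. Let $t\in F$ be a Lebesgue point of $\tilde c$, and put $\theta=\bar c(t)/2$. For almost all small $r,r'>0$,
\[
(X'(a+r)-\theta)_+\,(Y'(b+r')-\theta)_+\le|\tilde c(t+r+r')-\tilde c(t)| .
\]
The integral of the right side over $[0,s]^2$ is $o(s^2)$. So one of the two factors on the left has integral $o(s)$ over $[0,s]$, and \eqref{moves} gives $\mu(t+s)-\mu(t)\le\theta s+o(s)$. Thus $\Psi'\le0$ almost everywhere on $F$.

Lemma \ref{gap} now shows that $2\mu(t)\le\int_0^t\bar c$ for $t\in F$. At a point attaining $\mu(t)$, this contradicts \eqref{minorant} and \eqref{maximal}. Hence $F$ is empty, and $\bar c=1$ almost everywhere on $[0,t_0]$.

We can now reach a wall. A point of the quadrant with $a+b=t$ belongs to $\K_O$ exactly when
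\[
a\le a_t:=\min\{t,3-2u-v-t\},\qquad b\le b_t:=\min\{t,3-u-2v-t\}.
\]
Let $t>0$ be the largest number such that the line $a+b=t$ meets $\K_O$ and $\bar c=1$ almost everywhere on $[0,t]$. We claim that
\begin{equation}\label{half}
X(a_t)+Y(b_t)\le t .
\end{equation}
If not, then $a_t,b_t>0$, and by continuity, for all $t'$ near $t$,
\[
\int_0^{t'}\Big(X'(a)\mathbf 1_{a<a_{t'}}+Y'(t'-a)\mathbf 1_{t'-a<b_{t'}}\Big)\,da>t' .
\]
The integrand then exceeds $1$ on a set of positive measure. On that set both terms are positive, so $(a,t'-a)\in\K_O$. By \eqref{product}, $\bar c(t')=1$ for almost all $t'$ near $t$, contrary to the choice of $t$. This proves \eqref{half}.

By symmetry we may assume that $X(a_t)\le t/2$. Put $(a,b)=(a_t,t-a_t)\in\K_O$. By \eqref{minorant}, $U(a,b)\ge t$. If $b=0$, this contradicts \eqref{maximal}. So $a_t<t$, which means that $O+(a,b)$ lies on the first wall. Since $\Phi_1'\le\sigma_y$ and $\Phi_2'\le\sigma_x$,
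\[
P_1(O+(a,b))-P_1(O)\ge U(a,b)-X(a)-\frac{a+2b}3\ge\frac{t+a}3-X(a).
\]
The right side is nonnegative because $2X(a)\le t$ and $X(a)\le a$. Together with \eqref{atO} this proves \eqref{goal}. Theorem \ref{two} follows, and with it Theorems \ref{three}, \ref{main}, \ref{web} and \ref{space}. \qed

\subsection{Sharpness}
Use the jet maps of Section \ref{S2}, taking $\zeta=3/2$ in the planar case. For $m$ over a small ball on which $|\phi|\gtrsim1$, let
\[
f_i^m(x_i(m)+t)=\chi(Nt)e^{i\lambda(\xi_i(m)t+\omega_i(m)t^2/2)},
\]
where $\chi\ge0$ has small support and $\chi(0)=1$. By \eqref{taylor}, the planar forms have modulus $\gtrsim N^{-2}$ at this triple. By \eqref{taylor3} and stationary phase in $a\cdot t$, the form on $\R^3$ has modulus $\gtrsim N^{-7/2}$.

Choose $\gtrsim N$ points $m_k$ along a generic segment so that, for each $i$, the functions $f_i^{m_k}$ have disjoint supports. With independent random signs $\varepsilon_k,\varepsilon_k'$ and unimodular constants $z_k$, put
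\[
f_1=\sum\varepsilon_kf_1^{m_k},\qquad f_2=\sum\varepsilon_k'f_2^{m_k},\qquad f_3=\sum\varepsilon_k\varepsilon_k'z_kf_3^{m_k}.
\]
These functions are bounded. Only the diagonal terms survive in the expectation of the form, and we choose $z_k$ to make them positive. This gives the lower bounds $N^{-1}=\lambda^{-1/3}$ and $N^{-5/2}=\lambda^{-5/6}$. For Theorem \ref{web}, a smooth frequency cutoff to $[\lambda,2\lambda]$ changes $f_3$ by $O(\lambda^{-10})$. So all three exponents are optimal, even for bounded functions.

\begin{proof}[Proof of Corollary \ref{polytope}]
The last example shows that the norm is $\gtrsim\lambda^{-1/3}$. A single triple $f_i^m$ shows that it is $\gtrsim N^{-2+1/p+1/q+1/r}$.

Next suppose that $\phi(x_0,y_0)\ne0$. Choose $S_3$ with $S_3'(x_0+y)=S_x(x_0,y)$, and put $S_2(y)=S(x_0,y)-S_3(x_0+y)$. Then $S-S_2(y)-S_3(x+y)=O(|x-x_0|^2)$. Let $f$ be the indicator of $\{|x-x_0|\le c\lambda^{-1/2}\}$, and let $g=e^{-i\lambda S_2}$ and $h=e^{-i\lambda S_3}$ on small fixed intervals about $y_0$ and $x_0+y_0$. Then $|\Lambda|\gtrsim\lambda^{-1/2}$, so the norm is $\gtrsim\lambda^{-1/(2p')}$. Linear changes of variables give the same bound with $q$ or $r$ in place of $p$.

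For the upper bound let $\rho=(\frac1p,\frac1q,\frac1r)$ and $\rho_i'=\max\{\rho_i,\gamma\}$. Then $\gamma\le\rho_i'\le1-2\gamma$. Also $\sum\rho_i'\le2-3\gamma$: this follows from the definition of $\gamma$ if $\rho'=\rho$, and otherwise one entry of $\rho'$ equals $\gamma$. Hence
\[
\rho'=3\gamma\big(\tfrac13,\tfrac13,\tfrac13\big)+(1-3\gamma)\rho'',\qquad\rho''\in[0,1]^3,\quad\sum\rho_i''\le2 .
\]
At the exponents $1/\rho_i''$ the form is bounded uniformly in $\lambda$, by Young's inequality and the compact support of $\phi$. Interpolation with Theorem \ref{main} gives the bound $\lambda^{-\gamma+\epsilon}$ at $\rho'$, and H\"older's inequality gives it at $\rho$.
\end{proof}

\begin{thebibliography}{CLTT}

\bibitem[B]{B} J. Bourgain, \emph{A nonlinear version of Roth's theorem for sets of positive density in the real line}, J. Analyse Math. \textbf{50} (1988), 169--181.

\bibitem[C]{C} M. Christ, \emph{On trilinear oscillatory integral inequalities and related topics}, arXiv:2007.12753.

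\bibitem[CLTT]{CLTT} M. Christ, X. Li, T. Tao and C. Thiele, \emph{On multilinear oscillatory integrals, nonsingular and singular}, Duke Math. J. \textbf{130} (2005), 321--351.

\bibitem[CPZ]{CPZ} A. Cohen, C. Pohoata and D. Zakharov, \emph{Lower bounds for incidences}, arXiv:2409.07658.

\bibitem[DSY]{DSY} Y. Deng, Z. Shi and D. Yan, \emph{$L^2$ estimates of trilinear oscillatory integrals of convolution type on $\R^2$}, arXiv:2108.04762.

\bibitem[GSW]{GSW} L. Guth, N. Solomon and H. Wang, \emph{Incidence estimates for well spaced tubes}, Geom. Funct. Anal. \textbf{29} (2019), 1844--1863.

\bibitem[GX]{GX} P. T. Gressman and L. Xiao, \emph{Maximal decay inequalities for trilinear oscillatory integrals of convolution type}, arXiv:1511.05233.

\bibitem[Li]{Li} X. Li, \emph{Bilinear Hilbert transforms along curves I: the monomial case}, Anal. PDE \textbf{6} (2013), 197--220.

\bibitem[OPP]{OPP} T. Orponen, C. Puliatti and A. Py\"or\"al\"a, \emph{On Fourier transforms of fractal measures on the parabola}, arXiv:2401.17867.

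\bibitem[OS]{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

\bibitem[PSS]{PSS} D. H. Phong, E. M. Stein and J. Sturm, \emph{Multilinear level set operators, oscillatory integral operators, and Newton polyhedra}, Math. Ann. \textbf{319} (2001), 573--596.

\bibitem[RW]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem[WW]{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\bibitem[X]{X} L. Xiao, \emph{Sharp estimates for trilinear oscillatory integrals and an algorithm of two-dimensional resolution of singularities}, arXiv:1311.3725.

\end{thebibliography}

\end{document}
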